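\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}\newcommand{\cO}{\mathcal O}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}

\title{The Osterwalder-Schrader axioms imply the Haag-Kastler axioms in dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
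The Osterwalder-Schrader theorem produces Wightman fields from Schwinger functions, but further hypotheses have been needed to pass from these fields to a local net of von Neumann algebras. We show that for scalar fields in spacetime dimension $d\ge4$ no further hypothesis is needed. The Osterwalder-Schrader axioms, including clustering and the linear growth condition, imply polynomial energy bounds, and the smeared fields generate a Haag-Kastler net. We assume neither a Euclidean measure nor a mass gap. The energy bounds can fail when $d=3$. The proof uses $L^q$-type norms on the polynomial algebra of a wedge, built directly from the Bisognano-Wichmann theorem.
\end{abstract}

\tableofcontents

\section{Introduction}

A relativistic quantum field theory can be described by Schwinger functions, by Wightman fields, or by a Haag-Kastler net of von Neumann algebras. The theorem of Osterwalder and Schrader \cite{OS73,OS75} leads from the first description to the second. The step to the third is an old problem (see \cite[\S4]{BH00}), because unbounded operators which commute on a dense domain need not generate commuting von Neumann algebras.

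Earlier solutions add assumptions. Borchers and Zimmermann \cite{BZ64} require the vacuum to be an analytic vector, which already excludes the Wick cube of a free field. Driessler and Fr\"ohlich \cite{DF77} use linear energy bounds. The axioms of Glimm and Jaffe \cite{GJ87} posit a measure with exponential moments, and Schlingemann \cite{Sch99} starts from bounded Euclidean operators. Driessler, Summers and Wichmann \cite{DSW86} and Borchers and Yngvason \cite{BY90} assume generalized energy bounds and then characterize the existence of a net by an additional locality or positivity property. Polynomial energy bounds are also the standing hypothesis when fields are recovered from a net \cite{FH81}. For unitary vertex operator algebras both energy bounds and strong locality are now known \cite{WY26}, by arguments that use the Virasoro algebra.

In this article we ask whether the Osterwalder-Schrader axioms suffice on their own. Our main result appears below as Theorem~\ref{thm:bounds}.

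\begin{thmalpha}\label{A}
Let $d\ge4$, and let $\cF$ be a family of hermitian scalar Wightman fields on $\R^d$ with a unique vacuum. Suppose that the Schwinger functions of each field satisfy the linear growth condition \eqref{G}. Then for every $\phi\in\cF$ there is an $m$ such that $\phi(f)(1+H)^{-m}$ is bounded for all test functions $f$.
\end{thmalpha}

The hypotheses hold for every field reconstructed from the axioms E0$'$ and E1--E4 of \cite{OS75}. From Theorem~\ref{A} we obtain the net (Theorem~\ref{thm:net}).

\begin{thmalpha}\label{B}
Under the same hypotheses, the closures of the smeared fields generate a Poincar\'e covariant local net of von Neumann algebras for which the vacuum is cyclic. In particular, for scalar fields in dimension $d\ge4$, the Osterwalder-Schrader axioms imply the Haag-Kastler axioms.
\end{thmalpha}

Theorem~\ref{A} is false for $d=3$, and false without uniqueness of the vacuum (Remark~\ref{rem:sharp}). We do not treat fields with spin, or Wightman fields subject to no growth condition.

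We now describe the proof. By a chessboard estimate, it is enough to bound the Schwinger function of $p$ equally spaced points on a circle by $C^p$, at fixed spacing. If this fails, we select circles on which it fails extremally. Each half circle defines a state in which the field is very large. After normalizing the field and letting $p\to\infty$, we obtain a nonzero local field which does obey energy bounds, although the original one was not known to. An inequality of Bogoliubov type shows that the limiting field vanishes at spatial infinity in a state of finite energy. The Sobolev inequality in $d-1\ge3$ space dimensions shows that this is impossible.

Section~\ref{sec:holder} develops the estimates on the circle, and Section~\ref{sec:bounded} treats fields which already have energy bounds. The limit is taken in Section~\ref{sec:main}.

\section{Background}

\subsection{Wightman fields and Schwinger functions}

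Put $d=s+1$. We use the Wightman axioms \cite{SW64}, with invariant domain $\cD$ and translations $U(x)=e^{i(x^0H-\vec x\cdot\vec P)}$. The vacuum $\Omega$ spans the translation invariant vectors. Inner products are linear in the second variable. We write $\ip A=\ip{\Omega,A\Omega}$ and $A_x=U(x)AU(x)^*$.

The vectors $\Phi(z_1,\dots,z_n)=\phi_1(z_1)\cdots\phi_n(z_n)\Omega\in\cD$ are defined when $\Im z_1$ and all $\Im(z_{j+1}-z_j)$ lie in the forward cone $V_+$. They continue holomorphically to a neighborhood of all configurations of distinct Euclidean points $z_j=(i\tau_j,\vec x_j)$ with $\tau_j>0$, and their inner products there are the Schwinger functions $S_n$. The operator $e^{-\ell H}\phi(x)e^{-\ell H}$ is symmetric on $\cD$ and preserves $\cD$.

We say that $\phi$ has \textbf{linear growth} if there are $C,\beta>0$ such that its Schwinger functions satisfy
\begin{equation}\label{G}
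|S_n(x_1,\dots,x_n)|\le\big(Cn(\delta^{-1}+D)\big)^{\beta n}
\end{equation}
for $n\ge2$. Here $\delta$ and $D$ are the least and greatest distances between the points. Osterwalder and Schrader derive this estimate from E0$'$, E1 and E2, with $\delta$ replaced by the least gap between the times \cite[Thm.~4.1]{OS75}. That version implies \eqref{G}, since after a rotation all time gaps are at least $c\delta/n^2$.

For a symmetric operator $T$ with invariant domain and $n$ a power of $2$, repeated use of the Cauchy-Schwarz inequality gives
\begin{equation}\label{CS}
\|T\xi\|\le\|\xi\|^{1-1/n}\|T^n\xi\|^{1/n}.
\end{equation}

\subsection{Boosts and the chessboard estimate}

Let $W=\{x^1>|x^0|\}$, and put $r(x)=((x^1)^2-(x^0)^2)^{1/2}$ on $W$. The boosts $\Lambda(t)$ multiply $x^1\pm x^0$ by $e^{\pm t}$. Let $\cP(W)$ be the $*$-algebra of polynomials in the fields smeared with functions in $C_c^\infty(W^n)$. For $A\in\cP(W)$ we write $A(t)$ for the boosted operator and $\dot A$ for its derivative at $t=0$.

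We use two published results. The first is the theorem of Bisognano and Wichmann \cite{BW75,BW76}, whose proof does not depend on the dimension. For $A,B\in\cP(W)$, the function $\ip{AB(t)}$ extends to a bounded continuous function on $0\le\Im t\le2\pi$. The extension is holomorphic in the interior, and its value at $t+2\pi i$ is $\ip{B(t)A}$.

The second is the chessboard estimate \cite[Thm.~2.2]{FL78}. Let $F$ be a cyclically invariant $q$-linear functional, $q$ even, on a vector space with an antilinear involution $*$. Suppose that $F(c_{q/2}^*,\dots,c_1^*,c_1',\dots,c_{q/2}')$ is a positive semidefinite kernel. Then $\|c\|=F(c^*,c,\dots,c^*,c)^{1/q}$ is a seminorm, and $|F(c_1,\dots,c_q)|\le\prod\|c_j\|$.

\section{H\"older inequalities for wedge polynomials}\label{sec:holder}

We have no von Neumann algebra yet, so the analogs of the noncommutative $L^q$ norms must be built from correlation functions. The first lemma uses exponential bounds on boost orbits and a Gaussian factor in place of functional calculus, a device also used in \cite{Ten25}.

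\begin{lem}\label{lem:cont}
Let $A_1,\dots,A_n\in\cP(W)$.
\begin{enumerate}[(i)]
\item The function $F(t)=\ip{A_1(t_1)\cdots A_n(t_n)}$ extends smoothly to the tube $\Im t_1\le\dots\le\Im t_n\le\Im t_1+2\pi$. The extension is holomorphic in the interior and is $O(e^{C|t|^2})$. Write $\ip{A_1[\theta_1]\cdots A_n[\theta_n]}$ for $F(i\theta)$. This value is unchanged by a common shift of the angles, and by moving $A_1[\theta_1]$ to the end as $A_1[\theta_1+2\pi]$.
\item For $0\le\theta_1\le\dots\le\theta_n\le\pi$ there are vectors $A_1[\theta_1]\cdots A_n[\theta_n]\Omega$, analytic in the angles, whose inner products are given by (i) with $A[\theta]^*=A^*[-\theta]$. The closure of any $B\in\cP(W)$ acts on them as $B[0]$.
\item Let $0<\theta_1<\dots<\theta_n<\pi$, and let $x_j\in W$ have $x_j^0=0$. If each $f_j$ is supported close enough to $x_j$, then
\[
\phi_1(f_1)[\theta_1]\cdots\phi_n(f_n)[\theta_n]\Omega=\int\Phi\big(\Lambda(i\theta_1)y_1,\dots,\Lambda(i\theta_n)y_n\big)\prod f_j(y_j)\,dy .
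\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Put $u_j=t_{j+1}-t_j$. By temperedness, $F$ and its derivatives grow at most exponentially, so $G=e^{-\sum u_j^2}F$ is a Schwartz function of $u$. The Bisognano-Wichmann theorem continues $G$ in the single variable $u_j$ to $u_j+2\pi i$, where it is again a Schwartz function. Hence $e^{-2\pi k_j}\hat G(k)$ decreases rapidly for each $j$. By convexity so does $e^{-\alpha\cdot k}\hat G(k)$, whenever $\alpha_j\ge0$ and $\sum\alpha_j\le2\pi$. Fourier inversion gives the extension. The two invariances hold for real $t$, and therefore everywhere.

(ii) Integrate $A_1(t_1)\cdots A_n(t_n)\Omega$ against a narrow normalized Gaussian in $t-i\theta$. By shifting contours, the inner product of two such vectors is a Gaussian average of the function in (i) around the required point. So the vectors converge as the width tends to zero, and so do their images under $B$.

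(iii) Suppose first that the ratios $\theta_{j+1}/\theta_j$ are large. For small $z$ in the upper half plane, the points $\Lambda(z\theta_j)y_j$ then lie in the tube on which $\Phi$ was first defined. With $i\theta$ replaced by $z\theta$, both sides are holomorphic in $z$ and have the same boundary values, so they agree. Continuing in $\theta$ along a path gives the general case.
\end{proof}

From now on $q$, $q_j$ and $p$ denote powers of $2$. A \textbf{$q$-cell} is a linear combination of words $A_1[\theta_1]\cdots A_n[\theta_n]$ with angles between the \textbf{walls} $0$ and $2\pi/q$. The involution on cells takes adjoints and reflects the angles. Placing $q$ cells side by side around the circle defines a functional to which the chessboard estimate applies. We obtain seminorms $\|c\|_q$ with
\begin{equation}\label{holder}
|\ip{c_1\cdots c_q}|\le\prod\|c_j\|_q,\qquad \|cc'\|_q\le\|c\|_{2q}\|c'\|_{2q},\qquad\|c\|_2=\|c\Omega\|.
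\end{equation}
The second inequality is a special case of the first at level $2q$.

The empty cell has norm one. The seminorms are invariant under a common real boost of all letters and under translations along the edge of $W$. Also $\|c\|_q$ is the supremum of $|\ip{cc_2\cdots c_q}|$ over cells with $\|c_j\|_q\le1$, so the three lines theorem applies to $\|c\|_q$ as a function of the complexified angles.

For $A\in\cP(W)$ we put $\|A\|_q=\|A[\pi/q]\|_q$. For a field $\phi$, we let $N_q(r)^q\ge0$ be its Schwinger function at the vertices of a regular $q$-gon of radius $r$.

\begin{lem}\label{lem:gap}
Let $c=A_1[\theta_1]\cdots A_n[\theta_n]$ be a $q$-cell. Suppose that $\theta_j$ has distance at least $8\pi/q_j$ from the other angles and from the walls. Then
\[
\|c\|_q\le\prod\|A_j\|_{q_j}.
\]
Moreover $\|\phi(f)\|_q\le\int|f(x)|N_q(r(x))\,dx$. If $z_j$ are Euclidean points with polar coordinates $(r_j,\theta_j)$ in the $(x^1,\tau)$-plane, and the angles are separated as above with $q=2$, then $\|\Phi(z_1,\dots,z_n)\|\le\prod N_{q_j}(r_j)$.
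\end{lem}

\begin{proof}
The angle $\theta_j$ lies between the centers of two adjacent dyadic arcs of length $2\pi/q_j$. These arcs lie inside the cell and are disjoint for different $j$. If each letter is moved to one of its two centers and given an arbitrary real boost, the bound follows from the second inequality in \eqref{holder}. Now apply the three lines theorem in each variable in turn.

By Lemma~\ref{lem:cont}(iii) and boost invariance, $\|\phi(f)\|_q\le(N_q(r(x))+\varepsilon)\|f\|_1$ when $f$ is supported close to $x$. A partition of unity gives the second claim. The third follows from the first two by letting the $f_j$ tend to delta functions.
\end{proof}

\begin{lem}\label{lem:interp}
Let $X=X^*\in\cP(W)$, and let $k\le q/2$ be a power of $2$. Then
\[
\|X\|_{2k}\le\|X^k\Omega\|^{1/k},\qquad \|X\|_q^{q/2}\le\|X\|_{32k}^{k}\,\|X\|_{16q}^{q/2-k}.
\]
\end{lem}

\begin{proof}
A $2k$-cell consisting of a boost of $X$ on either wall has norm $\|X^2\|_k^{1/2}$, where $\|X^2\|_1$ means $\ip{X^2}$. By the three lines theorem $\|X\|_{2k}\le\|X^2\|_k^{1/2}$. Iterating gives the first inequality.

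The number $\|X\|_q^{q/2}$ is the norm of a $2$-cell divided into $q/2$ equal slots, with $X$ at the center of each. Group the slots into blocks of $k$. For each block, form a new configuration by halving all slots and then widening each slot of that block by $\pi/2k$. The original angles are the average of these configurations. The logarithm of the norm, maximized over real boosts of the letters, is convex in the angles. Lemma~\ref{lem:gap} bounds it at each new configuration by the stated product.
\end{proof}

Let $\xi$ be a Killing field with $\Lambda(t)_*\xi=e^{\pm t}\xi$. Write $A^\sigma$ for the image of $A$ under its flow, and $\xi A$ for the derivative at $\sigma=0$. Invariance of $\Omega$, continued from real boosts, gives the Ward identity
\begin{equation}\label{ward}
\sum_je^{\mp i\theta_j}\ip{A_1[\theta_1]\cdots(\xi A_j)[\theta_j]\cdots A_n[\theta_n]}=0 .
\end{equation}
A cyclic identity of this kind is used by Kibe and Roy \cite{KR26} for the $L^p$ spaces of a half-sided modular inclusion.

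Now let $A=A^*$ have $\|A\|_p=1$, where $p\ge4$. Put $\vartheta=2\pi/p$ and $\theta_j=(j-\frac12)\vartheta$, and define
\[
\Psi=A[\theta_1]\cdots A[\theta_{p/2}]\Omega,\qquad\omega(Y)=\ip{\Psi,Y\Psi}.
\]
Then $\Psi$ is a unit vector.

\begin{lem}\label{lem:mono}
We have $\ip{\Psi,H\Psi}=-\sin(\pi/p)^{-1}\frac d{d\sigma}\|A_{\sigma e_1}\|_p\big|_{\sigma=0}$. Consequently, for every $q\ge4$ and every self-adjoint $Y\in\cP(W)$, the norm $\|Y_{\sigma e_1}\|_q$ is nonincreasing in $\sigma\ge0$.
\end{lem}

\begin{proof}
For $\xi=\partial_1\pm\partial_0$ we have $\xi A=\pm i[H\mp P_1,A]$. As in \eqref{ward}, $\pm i(H\mp P_1)\Psi$ is the sum over $j\le p/2$ of $e^{\mp i\theta_j}$ times $\Psi$ with its $j$th letter replaced by $\xi A$. By cyclicity, each of these vectors has the same inner product $\frac d{d\sigma}\|A^\sigma\|_p$ with $\Psi$. Since $\sum_je^{\mp i\theta_j}=\mp i/\sin(\pi/p)$, averaging over the two signs gives the formula. Monotonicity follows from $H\ge0$.
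\end{proof}

The next estimate is a form of the Bogoliubov inequality. Write $\Psi_\theta(Y)$ for the vector $\Psi$ with $Y[\theta]$ inserted in its place in the angular order.

\begin{prop}\label{prop:bog}
Let $Y=Y^*\in\cP(W)$, let $\xi$ be as in \eqref{ward}, and put $\lambda(\sigma)=\log\|A^\sigma\|_p$. Then
\[
|\omega(\xi Y)|^2\le\frac{\lambda''(0)}{1-\cos\vartheta}\sum_{k=0}^{p/2-1}\|\Psi_{(k+1)\vartheta}(Y)-\Psi_{k\vartheta}(Y)\|^2 .
\]
\end{prop}

\begin{proof}
Put $D=\xi A-\lambda'(0)A$. Let $y_j=\Psi_{j\vartheta}(Y)$ for $0\le j\le p/2$. For $0\le j<p/2$, let $v_j$ be $\Psi$ with its $(j+1)$st letter replaced by $D$. By cyclicity we may write
\[
\ip{y_i,y_j}=G_{i+j},\qquad\ip{v_i,y_j}=K_{i+j},\qquad\ip{v_i,v_j}=E_{i+j+1}.
\]
Let $E_0+\lambda'(0)^2$ be the expectation of the full circle with one letter replaced by $\xi^2A$, and put $\zeta=e^{\pm i\vartheta}$. Differentiating $\|A^\sigma\|_p^p$ twice, and applying \eqref{ward}, gives
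\[
\sum_{j=0}^{p-1}E_j=\lambda''(0),\qquad\sum_{j=0}^{p-1}\cos(j\vartheta)E_j=0,\qquad|\omega(\xi Y)|=\Big|\sum_{j=0}^{p-1}\zeta^jK_j\Big|.
\]
The second identity uses $E_j=E_{p-j}$. Subtracting $\lambda'(0)A$ does not affect the last two sums, because $\sum\zeta^j=0$.

Put $Q(t)=\prod_{k=2}^{p/2-1}(1-\zeta^kt)$, and define
\[
f(t)=(1-t)(1-\bar\zeta t)Q(t),\qquad g(t)=(1+t)Q(t).
\]
These have degrees $p/2$ and $p/2-1$. Factoring $1-t^p$ and summing geometric series shows that, for real $t$,
\[
\bar gf=\sum_{j=0}^{p-1}\zeta^jt^j,\qquad|f|^2=(1-t)^2\sum_{k=0}^{p/2-1}t^{2k},\qquad|g|^2=\sum_{j=1}^{p-1}\frac{1-\cos j\vartheta}{1-\cos\vartheta}\,t^{j-1}.
\]
Let $f_j$ and $g_j$ be the coefficients of $f$ and $g$, and put $y=\sum f_jy_j$ and $v=\sum g_jv_j$. Then $|\ip{v,y}|=|\omega(\xi Y)|$ and $\|v\|^2=\lambda''(0)/(1-\cos\vartheta)$. Finally $\|y\|^2=\sum_k(G_{2k}-2G_{2k+1}+G_{2k+2})$, which is the sum in the statement.
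\end{proof}

\section{Local fields with energy bounds}\label{sec:bounded}

In this section there is no vacuum and no Lorentz symmetry. Let $U$ be a strongly continuous unitary representation of $\R^d$ on a Hilbert space $\cK$, with spectrum in $\overline V_+$. Let $\cK_j$, $j\in\mathbb Z$, be the Sobolev spaces of $1+H$, and let $\cK_\infty$ be their intersection.

An \textbf{energy-bounded field} is a hermitian form $\varphi$ such that $\|e^{-\ell H}\varphi e^{-\ell H}\|\le C\ell^{-\kappa}$ for some $\kappa$ and all $\ell\le1$. Taking Laplace transforms shows that $(1+H)^{-m/2}\varphi(1+H)^{-m/2}$ is bounded for some even $m$. Put $\varphi(f)=\int f(x)\varphi_x\,dx$. Commutators with $H$ only differentiate $f$, so $\varphi(f)$ maps $\cK_{j+m}$ to $\cK_j$ for all $j$. A family of such fields is \textbf{local} if smeared fields with spacelike separated supports commute on $\cK_\infty$.

For a closed operator $T$, let $W^*(T)$ be the smallest von Neumann algebra with which $T$ is affiliated. The next statement is the Minkowski analog of the strong locality theorem for vertex operator algebras \cite{WY26}. We need it in the absence of a vacuum, so we give a direct proof.

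\begin{prop}\label{prop:strong}
Let $\varphi,\varphi'$ belong to a local family of energy-bounded fields. If $f,g\in C_c^\infty(\R^d)$ are real and have spacelike separated supports, then $W^*(\overline{\varphi(f)})$ and $W^*(\overline{\varphi'(g)})$ commute.
\end{prop}

\begin{proof}
Put $T=\varphi(f)$, $B=\varphi'(g)$ and $B_n=\ad_H^nB$. Each $B_n$ commutes with $T$. Fix $z\in\mathbb C$ and define
\[
C_\varepsilon=(T+z)e^{-\varepsilon H}(T+\bar z).
\]
This operator is bounded and positive, and maps $\cK$ into $\cK_\infty$. As $\varepsilon\downarrow0$ its quadratic form increases to $\|(T^*+\bar z)\eta\|^2$. By monotone convergence of forms \cite{Sim78}, $(1+C_\varepsilon)^{-1}$ converges strongly to $R_z=(1+|T^*+\bar z|^2)^{-1}$.

Let $m$ serve for both fields, and put $N=3m+1$. Expand $e^{-\sigma H}B_ke^{-(\varepsilon-\sigma)H}$ in $\sigma$ by Taylor's formula. In the remainder one of the two exponentials has time at least $\varepsilon/2$. Hence, for $k<N$,
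\[
C_\varepsilon B_k=\sum_{n<N-k}\frac{(-\varepsilon)^n}{n!}B_{k+n}C_\varepsilon+O(\varepsilon^{N-k-3m}),
\]
with the error measured in operator norm.

Define functions $F_k$ by $\sum_kF_k(c)u^k=(1+ce^{-u})^{-1}$. Each $F_k$ is a polynomial in $(1+c)^{-1}$, so $F_k(C_\varepsilon)$ is bounded uniformly in $\varepsilon$ and preserves $\cK_\infty$. The last display gives
\[
(1+C_\varepsilon)\sum_{k<N}\varepsilon^kB_kF_k(C_\varepsilon)=B+O(\varepsilon).
\]
Apply $(1+C_\varepsilon)^{-1}$, take matrix elements between $\eta,\eta'\in\cK_\infty$, and let $\varepsilon\to0$. We get $\ip{\eta',R_zB\eta}=\ip{B\eta',R_z\eta}$.

The same holds for small time translates of $B$. Therefore a smooth average of $R_z$ over a short time interval commutes weakly with $B$. Such an average preserves $\cK_\infty$, so it commutes with $\overline B$. Shrinking the interval shows that $R_z\in W^*(\overline B)'$.

A unitary in $W^*(\overline B)$ thus commutes with every $R_z$. It therefore preserves the domain of $T^*$ and all the norms $\|(T^*+\bar z)\eta\|$. Hence it preserves $\ip{\eta,T^*\eta}$, and by polarization it commutes with $T^*$.
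\end{proof}

Fix a smooth probability density $g$ on $\R^s$ supported in the ball $|\vec y-3e_1|\le1$, and put $g_R(\vec y)=R^{-s}g(\vec y/R)$. The next result says that an energy-bounded field cannot fade out at spatial infinity. It is related in spirit to Buchholz's harmonic analysis of local operators \cite{Buc90}.

\begin{prop}\label{prop:rigid}
Let $s\ge3$, and let $\varphi$ be a local energy-bounded field. Let $f\in C_c^\infty(\R^d)$ be real, put $T=\overline{\varphi(f)}$, and let $\Psi\in D(H^{1/2})$. Suppose that $\Psi\in D(T_x^*)$ for all $x$, and that for every $t\in\R$
\[
\int g_R(\vec y)\,\|T_{(t,\vec y)}^*\Psi\|^2\,d\vec y\to0\qquad\text{as }R=2^j\to\infty .
\]
Then $T_xe^{-\tau H}\Psi=0$ for all $x$ and all $\tau>0$.
\end{prop}

\begin{proof}
Let $h$ be a smooth compactly supported probability density on $\R^d$. For $\lambda>0$ define
\[
Z=\int h(x)\big(TT^*(1+TT^*)^{-1}\big)_x\,dx,\qquad B=\int h(x)\big(Z(\lambda+Z)^{-1}\big)_x\,dx,
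\]
and put $b_\lambda(\vec y)=\ip{\Psi,B_{\vec y}\Psi}$. The operator $B$ and its translation derivatives are bounded uniformly in $\lambda$. By Proposition~\ref{prop:strong} they commute with their spatial translates beyond a fixed distance.

For real $u\in C_c^\infty(\R^s)$ let $X=\int u(\vec y)B_{\vec y}\,d\vec y$, and let $P=H\pm P_k\ge0$. Locality gives $\|[X,[X,P]]\|\le C\|u\|_2^2$. Hence for all real $t$
\[
0\le\ip{e^{itX}\Psi,Pe^{itX}\Psi}\le\ip{\Psi,P\Psi}+t\ip{\Psi,i[P,X]\Psi}+Ct^2\|u\|_2^2 .
\]
It follows that $|\ip{\Psi,[P,X]\Psi}|\le C\|u\|_2$. Subtracting the two choices of sign, we get $\|\nabla b_\lambda\|_2\le C$ uniformly in $\lambda$.

By the Sobolev inequality there are constants $c_\lambda$ with $\|b_\lambda-c_\lambda\|_{2s/(s-2)}\le C$. Since $Z(\lambda+Z)^{-1}\le Z/\lambda$, the hypothesis and dominated convergence give $\int g_Rb_\lambda\to0$. So $c_\lambda=0$.

As $\lambda\downarrow0$, the operator $Z(\lambda+Z)^{-1}$ increases to the support projection $E$ of $Z$. A vector lies in $\ker Z$ exactly when it is orthogonal to $U(x)\operatorname{ran}T$ for all $x$ in the open set $\{h>0\}$. By the spectrum condition it is then orthogonal to $U(x)\operatorname{ran}T$ for all $x$. Thus $E$ commutes with $U$, and $b_\lambda$ increases to the constant $\|E\Psi\|^2$. This constant lies in $L^{2s/(s-2)}$, so $E\Psi=0$. Hence $e^{-\tau H}\Psi\in\cK_\infty$ is orthogonal to the range of each symmetric operator $T_x$, which proves the claim.
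\end{proof}

\section{Energy bounds from linear growth}\label{sec:main}

Let $s\ge3$ and fix $\phi\in\cF$. By \eqref{G} we have $N_q(qu)\le Cq^{2\beta}(u+u^{-1})^\beta$. Define
\[
w(u)=(u+u^{-1})^{-\beta-1},\qquad M(q)=\max_{u>0}w(u)N_q(qu)\le Cq^{2\beta}.
\]
Our aim is to show that $M$ is bounded. \emph{Until the proof of Theorem~\ref{thm:bounds} we assume that it is not.}

\subsection{Extremal circles}

Maximizing $q^{-2\beta-1}M(q)$ over $q\ge q_0$, for suitable $q_0\to\infty$, gives a sequence $p\to\infty$ with
\[
M(p)\to\infty,\qquad M(q)\le(q/p)^{2\beta+1}M(p)\quad(q\ge p).
\]
Constants below do not depend on $p$. Let the maximum defining $M(p)$ be attained at $u=\epsilon$, and put $L=N_p(p\epsilon)$. Then $\epsilon+\epsilon^{-1}\le Cp^{2\beta}$.

We replace $\phi(x)$ by $L^{-1}\phi(\epsilon x)$, rescale $U$ to match, and keep the same notation. Now $N_p(p)=1$. Since $|d\log w/d\log u|\le\beta+1$, we have with $\gamma=3\beta+2$
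\begin{equation}\label{reg}
N_q(r)\le C(q/p)^\gamma(\rho/p)^\gamma\qquad(q\ge p,\ \ p/2\le r\le\rho).
\end{equation}
Maximality at $r=p$ gives $|(\log N_p)'(p)|\le C/p$ and $(\log N_p)''(p)\le C/p^2$. We also have $\|e^{-\ell H}\phi(0)\Omega\|=N_2(\ell)\le C\ell^{-\beta}/M(p)$ for $\ell\le1$. Therefore
\begin{equation}\label{vac}
\|\phi(f)\Omega\|\to0\qquad\text{for every fixed test function }f .
\end{equation}

Put $x_0=pe_1$, and consider the Killing fields
\[
\xi_1^\pm=\partial_1\pm\partial_0,\qquad\xi_k^\pm=p^{-1}\big((x^1\mp x^0)\partial_k-x^k\xi_1^\pm\big)\quad(2\le k\le s).
\]
They satisfy the hypothesis of \eqref{ward}. Along their flows from $x_0$ we have $r^2=p^2+2p\sigma$ and $r^2=p^2-\sigma^2$, respectively. So $\log N_p(r)$ has second derivative at most $C/p^2$ along each flow.

Let $A=\phi(f_A)/\|\phi(f_A)\|_p$, where $f_A$ is a probability density supported very close to $x_0$. Let $\Psi=\Psi_p$ and $\omega$ be as in Section~\ref{sec:holder}. By Lemma~\ref{lem:cont}(iii), as $f_A$ tends to a delta function, $\|\phi(f_A)^\sigma\|_p$ converges in $C^2$ near $\sigma=0$ to $N_p(r)$ along the flow. At the same time $\Psi_p$ converges to the Euclidean vector of $p/2$ points on a half circle of radius $p$. Using Lemma~\ref{lem:mono}, we may therefore arrange that $\|\phi(f_A)\|_p\to1$ and
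\begin{equation}\label{choice}
\lambda''(0)\le C/p^2\ \text{ for each }\xi_k^\pm,\qquad\ip{\Psi_p,H\Psi_p}\le C,\qquad\|\Psi_p-\Psi_p^0\|\to0 .
\end{equation}
Here $\Psi_p^0\in\cD$ is that Euclidean vector, with the points moved very slightly so that their times are distinct.

Let $v=p^{-1}(x^1\partial_0+x^0\partial_1)$. Fix an integer $m>5\gamma+5$, and put $|f|=\sum_{j\le m}\|v^jf\|_1$.

\begin{lem}\label{lem:smooth}
Let $p\le q\le128p$. Let $c$ be a $q$-cell consisting of $n\le4$ letters $\phi(f_j)$ at arbitrary angles, possibly together with $A$ at the center. Suppose that $p/2\le r\le\rho$ on each $\supp f_j$, where $\rho\ge2p$. Then $\|c\|_q\le C(\rho/p)^{4\gamma}\prod|f_j|$.
\end{lem}

\begin{proof}
Move the angles of the $\phi(f_j)$ linearly, as $\sigma$ runs from $0$ to $1$, to positions in the same order whose distances from one another, from $A$ and from the walls are at least $c/p$. At time $\sigma$ these distances are at least $c\sigma/p$. Each $\sigma$-derivative replaces some $f_j$ by a bounded multiple of $vf_j$. By Lemma~\ref{lem:gap} and \eqref{reg}, the derivatives of order at most $m$ have norm at most $C\sigma^{-5\gamma}(\rho/p)^{4\gamma}\prod|f_j|$. Now use Taylor's formula about $\sigma=1$. Its remainder carries the factor $\sigma^{m-1}$.
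\end{proof}

Applying Lemma~\ref{lem:gap} to a $(p/2)$-cell with letters $A,Y,A$, we also find that for every $Y\in\cP(W)$
\begin{equation}\label{omega}
|\omega(Y)|\le C\|Y\|_{8p}.
\end{equation}

\subsection{The field far from the circle}

Fix a real $f\in C_c^\infty(\R^d)$ which is invariant under spatial rotations. Put
\[
B=\phi(f)^2,\qquad b_p(\vec y)=\omega(B_{x_0+\vec y}),\qquad\bar b_p(R)=\int g_Rb_p .
\]
Constants in this subsection may depend on $f$.

\begin{lem}\label{lem:drift}
For all small $\delta>0$ and all large powers of two $R$,
\[
\limsup_p|\bar b_p(R)-\bar b_p(e^{\delta p})|\le CR^{-1/2}+C\delta^{1/2}.
\]
\end{lem}

\begin{proof}
Let $u$ be real and supported in the region $R\le y^1\le R'$, $|\vec y|\le2y^1$, where $R\le 2p$. Put $Y=\int u(\vec y)B_{x_0+\vec y}\,d\vec y$. The boosts $Y(t)$ are spacelike to $A$ for $|t|\le t_0$, where $pt_0\ge cR$. In particular $\Psi_\theta(Y)$ is continuous in $\theta$, with piecewise derivative $i\Psi_\theta(\dot Y)$. By Proposition~\ref{prop:bog} and \eqref{choice},
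\[
|\omega(\xi_k^\pm Y)|^2\le C\vartheta\int_0^\pi\|\Psi_\theta(\dot Y)\|^2\,d\theta .
\]

Let $G_\theta(t+i\alpha)$ be the expectation of the full circle of letters $A$, with $\dot Y(t)$ inserted at the two angles $\alpha$ and $\alpha+2\theta$. By locality and Morera's theorem, $G_\theta$ is holomorphic in the strip $|t|<t_0$. It has period $i\vartheta$. By \eqref{holder} and Lemma~\ref{lem:smooth} it is bounded by $CR'^{C}\|u\|_1^2$. Its $n$th Fourier coefficient is therefore smaller than this bound by the factor $e^{-|n|pt_0}$. So $G_\theta$ is constant on the imaginary axis up to an error
\[
\mathcal E=CR'^C\|u\|_1^2e^{-cR}.
\]
In particular $\|\Psi_\theta(\dot Y)\|^2=G_\theta(-i\theta)=G_\theta(0)+O(\mathcal E)$.

The function $\theta\mapsto G_\theta(0)$ is a total derivative. By cyclicity, $\int_0^\pi G_\theta(0)\,d\theta=\frac1{2i}\omega([Y,\dot Y])$. In this commutator only pairs of points at bounded distance contribute. The pair at $\vec y$ contributes $p+y^1$ times a translate of a polynomial of degree four localized near $x_0$, with test functions in a bounded family. Apply Lemmas~\ref{lem:smooth} and~\ref{lem:mono} to its real and imaginary parts, and then use \eqref{omega}. We obtain
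\begin{equation}\label{dirichlet}
|\omega(\xi_k^\pm Y)|^2\le C\int(1+y^1/p)\,u^2\,d\vec y+\mathcal E .
\end{equation}

Now average over the two signs. Since $B$ is rotation invariant, this gives the bound \eqref{dirichlet} for the squares of the integrals of $u$ against
\[
\partial_1b_p\qquad\text{and}\qquad(1+y^1/p)\partial_kb_p-(y^k/p)\partial_1b_p .
\]
On the support of $u$, each $\partial_kb_p$ is a combination of these with bounded coefficients. So the same bound holds for $|\int\vec u\cdot\nabla b_p|^2$, where $\vec u$ is any vector field with such support.

For $R_1<R_2$ we have $g_{R_1}-g_{R_2}=\operatorname{div}\vec u$, where $\vec u=\int_{R_1}^{R_2}\vec y\,g_\rho\,d\rho/\rho$. This field is supported in the region above with $R=2R_1$ and $R'=4R_2$, and $|\vec u|\le C|\vec y|^{1-s}$. If $R_2=2R_1\le p$, we get $|\bar b_p(R_1)-\bar b_p(2R_1)|^2\le C/R_1$. If $R_1=p$ and $R_2=e^{\delta p}$, then $\mathcal E\to0$ for small $\delta$, and
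\[
|\bar b_p(p)-\bar b_p(e^{\delta p})|^2\le\frac Cp\int_p^{4e^{\delta p}}\rho^{2-s}\,d\rho+o(1)\le C\delta+o(1).
\]
Summing these estimates proves the lemma.
\end{proof}

The next lemma is the only place where uniqueness of the vacuum is used. Its first step is a variant of the cluster estimate of Araki, Hepp and Ruelle \cite{AHR62}.

\begin{lem}\label{lem:far}
For every $\delta>0$ we have $\bar b_p(e^{\delta p})\to0$.
\end{lem}

\begin{proof}
We first show that a self-adjoint polynomial $Z$ localized in a double cone of radius $\rho$ satisfies
\begin{equation}\label{poincare}
\ip{Z^2}\le\ip Z^2+C\rho\,\ip{ZHZ}.
\end{equation}
Let $\mu$ be the energy-momentum spectral measure of $(Z-\ip Z)\Omega$. It has no mass at the origin. The function
\[
\ip{[Z,[H,Z_{\vec y}]]}=2\int k_0\cos(\vec k\cdot\vec y)\,d\mu
\]
vanishes for $|\vec y|>2\rho$. So the even part of the image of $k_0\mu$ on $\R^s$ has a density bounded by $C\rho^s\ip{ZHZ}$. Its total mass is $\ip{ZHZ}$. Since $k_0\ge|\vec k|$, we have $\int d\mu\le\int|\vec k|^{-1}k_0\,d\mu$. Splitting this integral at $|\vec k|=1/\rho$ proves \eqref{poincare}.

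Now put $\rho=e^{\delta p}$ and $X=\int g_\rho(\vec y)(B_{x_0+\vec y}-\ip B)\,d\vec y$. We claim that for each $k$
\begin{equation}\label{moments}
\|X^k\Omega\|\le\rho^{-k+o(1)}.
\end{equation}
The vacuum expectation of a product of a fixed number of spatial translates of $B$ and $[H,B]$ is at most $p^C=\rho^{o(1)}$, uniformly in the positions. To see this, split the product into commuting clusters of bounded diameter. Separate the clusters by repeated use of $\|Z_1Z_2\Omega\|^2=\ip{Z_1^*Z_1\Omega,Z_2^*Z_2\Omega}$. Then use temperedness, together with $\epsilon^{\pm1}\le Cp^{2\beta}$ and $L\ge1$.

By locality, the symmetric operator $\Gamma_l=\rho^{s(2l-1)}\ad_X^{2l}H$ is an integral of such products against a measure of bounded mass. So $\|\Gamma_l^nX^j\Omega\|\le\rho^{o(1)}$ for fixed $l$, $n$ and $j$. By \eqref{CS} with $n$ large, if \eqref{moments} holds for the exponent $j$, then also $\|\Gamma_lX^j\Omega\|\le\rho^{-j+o(1)}$.

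The polynomial $(a^k-b^k)^2$ is a linear combination of the polynomials $(a-b)^{2l}(ab)^{k-l}$ with $1\le l\le k$. Take $a$ and $b$ to be left and right multiplication by $X$. This gives
\[
\ip{X^kHX^k}=-\tfrac12\ip{[X^k,[X^k,H]]}=\sum_{l=1}^kc_l\,\rho^{-s(2l-1)}\ip{X^{k-l}\Omega,\Gamma_lX^{k-l}\Omega}.
\]
Assume \eqref{moments} for exponents below $k$. Since $s(2l-1)-1\ge2l$, we get $\rho\ip{X^kHX^k}\le\rho^{-2k+o(1)}$. Also $\ip X=0$, and for $k\ge2$ we have $|\ip{X^k}|\le\|X\Omega\|\,\|X^{k-1}\Omega\|$. Thus \eqref{poincare} proves \eqref{moments} by induction.

By Lemmas~\ref{lem:smooth} and~\ref{lem:mono}, $\|X\|_{128p}\le C$. For each fixed power of two $k$, Lemma~\ref{lem:interp} and \eqref{moments} now give
\[
\|X\|_{8p}^{4p}\le\rho^{-k+o(1)}C^{4p},\qquad\text{so that}\qquad\limsup_p\|X\|_{8p}\le Ce^{-\delta k/4}.
\]
The constant does not depend on $k$, so $\|X\|_{8p}\to0$. The lemma follows from \eqref{omega} and \eqref{vac}.
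\end{proof}

Letting $\delta\to0$ in Lemmas~\ref{lem:drift} and~\ref{lem:far}, we conclude that for large powers of two $R$
\begin{equation}\label{decay}
\limsup_p\bar b_p(R)\le CR^{-1/2}.
\end{equation}

\subsection{The limiting field}

Put $a_\ell=e^{-\ell H}\phi(x_0)e^{-\ell H}$ for $0<\ell\le1$. A \textbf{string} is a sequence of vectors
\[
\eta_p=U(z_0)a_{\ell_1}U(z_1)\cdots a_{\ell_n}U(z_n)\Psi_p^0,
\]
where $z_j=(i\tau_j,\vec y_j)$ with $\tau_j>0$, and none of the parameters depends on $p$.

\begin{lem}\label{lem:trunc}
There are a constant $C_0$ and operators $\tilde a_\ell$, with $\|\tilde a_\ell\|\le\kappa_\ell:=3C_0\ell^{-\gamma-1}$, for which the following holds. Every string is bounded, and
\[
\|(a_\ell-\tilde a_\ell)U(z)\eta_p\|\le\kappa_\ell\,o(1)
\]
uniformly for $\ell\le1$ and for $z$ in compact subsets of the tube $\Im z+\tau_0e_0\in V_+$.
\end{lem}

\begin{proof}
Let $z$ range over a compact set of Euclidean points of the tube. We claim that for large $p$
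\begin{equation}\label{stadium}
\|a_\ell^pU(z)\eta_p\|\le(p/\ell)^C(C_0\ell^{-\gamma})^p,
\end{equation}
where $C_0$ does not depend on the string.

The vector on the left is Euclidean. In the $(x^1,\tau)$-plane its points consist of three groups:
\begin{enumerate}[(a)]
\item $p$ points on the line $x^1=p$, at heights $\ell,3\ell,\dots,(2p-1)\ell$;
\item $n$ points at bounded distance from the corner $(p,2p\ell)$, lying above the first group;
\item a half circle of radius $p$ lying above both, centered at bounded distance from $(0,2p\ell)$.
\end{enumerate}
View them from a point $(\sigma,0)$ with $0\le\sigma\le1$. All radii lie in $[p/2,5p]$. Within (a), and within (c), the angles are at least $c\ell/p$ from one another and from the walls, with $c$ universal.

For two points $(u,\tau)$ and $(u',\tau')$, the sine of the angle between them is
\[
(\tau'-\tau)(u-\sigma)+\tau(u-u')
\]
divided by the product of the radii. Near the corner, $\tau(u'-u)\le C(p\ell+1)$. So the remaining pairs of angles are also separated by $c\ell/p$, apart from boundedly many pairs near the corner. For these pairs $|\tau'-\tau|$ is bounded below, and a suitable choice of $\sigma$ separates all of them by a multiple of $p^{-2}$. Now \eqref{stadium} follows from Lemma~\ref{lem:gap} and \eqref{reg}.

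For $\lambda\ge1$, let $Q_\lambda$ be the spectral projection of $|\overline{a_\ell}|$ for $(\lambda\kappa_\ell,\infty)$. Put $\tilde a_\ell=\overline{a_\ell}(1-Q_1)$. By \eqref{stadium}, $\|Q_\lambda U(z)\eta_p\|\le(2\lambda)^{-p}$ for large $p$ and Euclidean $z$. Integrating in $\lambda$ gives the estimate of the lemma for Euclidean $z$. Induction on $n$ then shows that strings are bounded.

The functions $z\mapsto Q_\lambda U(z)\eta_p$ are therefore uniformly bounded and holomorphic on the tube. The Euclidean points form a maximal totally real subspace, so the two constants theorem gives $\|Q_\lambda U(z)\eta_p\|\le C(2\lambda)^{-cp}$ on compact subsets. Integrating in $\lambda$ again completes the proof.
\end{proof}

\begin{lem}\label{lem:tail}
Let $f_p$ be supported in a fixed ball about $x_0$, with $|f_p|$ bounded. Then $\|H\phi(f_p)\eta_p\|$ is bounded for every string.
\end{lem}

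\begin{proof}
For $\ell<\tau_0/2$, Lemma~\ref{lem:trunc} gives $\|e^{-\ell H}\phi(x_0)U(z)\eta_p\|\le C\ell^{-\gamma-1}$, locally uniformly for $z$ in a complex neighborhood of $\R^d$. Taking the Laplace transform in $\ell$, the function
\[
u_p(x)=(1+H)^{1-m}\phi(x_0)U(x_0-x)\eta_p
\]
and its derivatives are bounded on the ball, uniformly in $p$. We have weakly
\[
\phi(f_p)\eta_p=\int f_p(x)(1+H)^{m-1}U(x-x_0)u_p(x)\,dx .
\]
The vector field $v$ is divergence free, and $(1+v)U(x)=(1+iP_v)U(x)$ with $P_v=(x^1H-x^0P_1)/p$. On the ball $P_v\ge H/2$. So each integration by parts along $v$ gains a factor $(1+H)^{-1}$, and $m$ of them prove the lemma.
\end{proof}

Fix a free ultrafilter on the sequence of $p$. All remaining limits in $p$ are taken along it. Let $\cK$ be the closed span of the classes of strings in the ultraproduct Hilbert space.

This space is invariant under $e^{-\tau H}$ and the spatial translations. By analyticity it is invariant under all of $U$. The action is strongly continuous and has spectrum in $\overline V_+$, because every string begins with a factor $e^{-\tau_0H}$. By \eqref{choice}, the class $\Psi$ of $(\Psi_p)$ lies in $\cK$ and in $D(H^{1/2})$.

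By Lemma~\ref{lem:trunc}, the operators $\tilde a_\ell$ induce bounded operators on $\cK$ which act on strings as $a_\ell$ does. They are therefore of the form $e^{-\ell H}\varphi e^{-\ell H}$ for an energy-bounded field $\varphi$ on $\cK$. For a string $\eta$ and small $\ell$, the same lemma shows that $e^{-\ell H}\phi(f)_{x_0}\eta_p$ represents $e^{-\ell H}\varphi(f)\eta$. Lemma~\ref{lem:tail} lets us put $\ell=0$:
\begin{equation}\label{ident}
\varphi(f)\eta\ \text{ is the class of }\ \big(\phi(f)_{x_0}\eta_p\big).
\end{equation}
The span of the strings is dense and invariant under $e^{-\tau H}$, so it is a core for every power of $H$. Hence \eqref{ident} shows that $\varphi$ is local.

We can now prove the main result.

\begin{thm}\label{thm:bounds}
Let $d\ge4$, and let $\cF$ be a family of hermitian scalar Wightman fields with a unique vacuum, each having linear growth. If $\phi\in\cF$ satisfies \eqref{G} with exponent $\beta$, then
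\[
\|e^{-\ell H}\phi(0)e^{-\ell H}\|\le C\ell^{-\beta-1}\qquad(0<\ell\le1).
\]
In particular there is an $m$ such that $\phi(f)(1+H)^{-m}$ is bounded for all test functions $f$.
\end{thm}

\begin{proof}
Suppose that $M$ is unbounded, and carry out the construction above.

\emph{Step 1: the field vanishes in the limit.} Let $f$ be real and invariant under spatial rotations. By \eqref{ident},
\[
\|\varphi(f)_{\vec y}^*\Psi\|^2\le\lim_pb_p(\vec y).
\]
The functions $b_p$ are locally equicontinuous by Lemma~\ref{lem:smooth}, so this limit commutes with integration against $g_R$. The estimate \eqref{decay} applies to $f$ and to each of its time translates. Thus Proposition~\ref{prop:rigid} gives $\varphi(f)_xe^{-\tau H}\Psi=0$.

Let $f$ tend to a delta function, and put $\eta_p=e^{-\tau H}\Psi_p^0$. We find that $e^{-\ell H}\phi(x_0+x)\eta_p\to0$ for small $\ell>0$, locally uniformly in $x$. By Lemma~\ref{lem:tail}, $\phi(f_p)\eta_p\to0$ for every real sequence $f_p$ as in that lemma. Now write
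\[
\|\phi(f_p)\Psi_p\|^2=\ip{\phi(f_p)^2\Psi_p,\Psi_p-\eta_p}+\ip{\phi(f_p)\Psi_p,\phi(f_p)\eta_p}.
\]
The norms $\|\phi(f_p)^2\Psi_p\|$ are bounded by Lemma~\ref{lem:smooth}, and $\lim_p\|\Psi_p-\eta_p\|^2\le C\tau$. Since $\tau$ is arbitrary,
\begin{equation}\label{zero}
\phi(f_p)\Psi_p\to0 .
\end{equation}

\emph{Step 2: the field does not vanish in the limit.} In the full circle of letters $A$, replace $A[-\vartheta/2]$ by $A(\vartheta t)[\vartheta\alpha]$. Call the resulting expectation $k_p(t+i\alpha)$. Apply Lemma~\ref{lem:gap} to the cell formed by the four slots around angle zero. It shows that the $k_p$ are uniformly bounded holomorphic functions on the strip $-5/4<\alpha<1/4$. Their limit $k$ is holomorphic, and $k(-i/2)=1$.

For real $t$ we have $k_p(t)=\ip{\Psi_p',A(\vartheta t)\Psi_p}$. Here $\Psi_p'$ is $\Psi_p$ with its first letter deleted, and $\|\Psi_p'\|\le1$ by \eqref{holder}. For real $h\in C_c^\infty(\R)$, the operator $\int h(t)A(\vartheta t)\,dt$ has the form $\phi(f_p)$ with $f_p$ as in Lemma~\ref{lem:tail}. By \eqref{zero}, $\int hk=0$. So $k$ vanishes on $\R$, which is a contradiction.

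\emph{Step 3: the operator bound.} We have shown that $M$ is bounded for every field in $\cF$. Return to the original normalization, so that
\[
N_q(r)\le C(r/q+q/r)^{\beta+1}\qquad\text{for all $q$ and $r$}.
\]
Put $a=e^{-\ell H}\phi(0)e^{-\ell H}$. Let $\eta$ be a Euclidean vector with distinct times, built from any fields in $\cF$. Translate the points of $a^k\eta$ by $re_1$, with $r$ very large. A time gap $\tau$ becomes an angle asymptotic to $\tau/r$. Lemma~\ref{lem:gap}, with each $q_j$ comparable to $r$ divided by the adjacent time gaps, gives
\[
\|a^k\eta\|\le C_{\eta,\ell}\,(C\ell^{-\beta-1})^k\qquad\text{for all }k .
\]
The same bound holds for linear combinations of such $\eta$, and these are dense. By \eqref{CS}, $\|a\|\le C\ell^{-\beta-1}$. The last assertion of the theorem follows as at the start of Section~\ref{sec:bounded}.
\end{proof}

\section{Application to local nets}

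For an open bounded region $\cO\subset\R^d$, let $\cA(\cO)$ be the von Neumann algebra generated by the algebras $W^*(\overline{\phi(f)})$, where $\phi\in\cF$ and $f\in C_c^\infty(\cO)$ is real.

\begin{thm}\label{thm:net}
Under the hypotheses of Theorem~\ref{thm:bounds}, the algebras $\cA(\cO)$ form an isotone, Poincar\'e covariant net. Algebras of spacelike separated regions commute, and $\Omega$ is cyclic for $\bigvee_\cO\cA(\cO)$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:bounds}, the fields are energy-bounded. The domain $\cD$ is dense, consists of smooth vectors and is translation invariant, so it is a core for every power of $H$. The smeared fields therefore extend to the smooth vectors of $H$ without changing their closures, and they remain local there. Proposition~\ref{prop:strong} gives locality of the net. Isotony and covariance follow from the definition.

The projection onto the closure of $\bigvee\cA(\cO)\Omega$ commutes with every $\cA(\cO)$, and hence with every $\overline{\phi(f)}$. Its range contains all field polynomials applied to $\Omega$, so it is the identity.
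\end{proof}

\begin{rem}\label{rem:sharp}
Neither the dimension nor the uniqueness of the vacuum can be dropped from Theorem~\ref{thm:bounds}.

The massless free field in $d=3$ has a unique vacuum and satisfies \eqref{G}. On $\R^2$ there are test functions equal to any prescribed constant on a given disk whose derivatives, up to any fixed order, have arbitrarily small $L^2$ norm. Taking these as Cauchy data gives coherent states with $\|(1+H)^m\Psi\|$ bounded and $\ip{\Psi,\phi(f)\Psi}$ arbitrarily large. So this field has no polynomial energy bound. It does generate a local net, and we leave open whether Theorem~\ref{thm:net} holds for $d=3$.

In any dimension, a constant field equal to a Gaussian random variable satisfies \eqref{G} and all the axioms except uniqueness of the vacuum. It is unbounded, and $H=0$.
\end{rem}

\end{document}
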